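\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}{Fact}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}

\title{A Denjoy counterexample with log-Lipschitz derivative for every rotation number.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every irrational number $\alpha$ and every $\beta>2/3$ we construct a circle diffeomorphism with rotation number $\alpha$ and a wandering interval, whose derivative has modulus of continuity $t(\log 1/t)^\beta$. This settles Herman's critical case $\beta=1$ for all rotation numbers, including the Diophantine ones, and shows that it is not the threshold for any of them.
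\end{abstract}
\maketitle

\section{Introduction}
Let $\T=\R/\mathbb{Z}$ be the circle, with the arc-length distance $d$ and the Lebesgue measure $|\cdot|$. All our homeomorphisms preserve orientation. A non-degenerate arc $J$ is a \emph{wandering interval} of a homeomorphism $f$ with irrational rotation number if the arcs $f^n(J)$, $n\in\mathbb{Z}$, are pairwise disjoint. A \emph{Denjoy counterexample} is a $C^1$ diffeomorphism of $\T$ with irrational rotation number and a wandering interval. Such a map has a unique minimal set, which is a Cantor set. Given a modulus of continuity $\omega$, a diffeomorphism $f$ is \emph{of class $C^{1+\omega}$} if there is a constant $C$ such that
$$|Df(x)-Df(y)|\leq C\,\omega\big(d(x,y)\big)\qquad\text{for all }x,y\in\T.$$

By Denjoy's theorem \cite{Den32}, there is no counterexample when $\omega(t)=t$. It is a classical problem to decide how much this modulus has to be weakened before counterexamples with a given rotation number appear. We prove the following.

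\begin{thmx}\label{main}
Let $\alpha$ be irrational, let $\beta>2/3$, and put $\omega(t)=t(\log 1/t)^\beta$. There exists a Denjoy counterexample of class $C^{1+\omega}$ with rotation number $\alpha$. Its minimal set has Lebesgue measure at least $1/2$.
\end{thmx}

The construction bears a resemblance to the work of P. H\'ajek and A. Quilis on Lipschitz retracts \cite[Section 2.2]{HQ22}. They work with Cantor subsets of circles with positive measure, which they call \emph{threads}, and they choose a sequence of gap lengths by induction. Each gap already chosen may spoil a certain interval, its \emph{sweeping}. The sweepings have summable lengths, so a definite part of the thread always stays unswept, and the next step takes place at a finer scale inside that part. In \cite{HQ22} the unswept part supplies a gap that no Lipschitz map can jump over. For us the thread is the minimal set, its gaps include the iterates of $J$, and the unswept part supplies the room in which $Df$ oscillates so as to shorten the next iterates. We use this terminology, but no statement from \cite{HQ22}.

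We now describe what was known. M. Herman \cite[Chapter X]{Her79} obtained counterexamples with any irrational rotation number for $\omega(t)=t(\log 1/t)^\beta$ with $\beta>1$, and the case $\beta=1$ was left open. S.-h. Kim and T. Koberda \cite{KK20} extended this to concave moduli with $\int_0 dt/\omega(t)<\infty$. In the classical construction $Df=1$ on the minimal set, and then the integral condition cannot be avoided. Indeed, the iterates of a gap need at least of the order of $1/\omega(2^{-k})$ steps to shrink from length $2^{-k}$ to length $2^{-k-1}$, while their total length is finite. In the opposite direction, J. Hu and D. Sullivan \cite{HS97} extended Denjoy's theorem under hypotheses of Zygmund type.

Recently R. Prasad \cite{Pra26} constructed a counterexample of class $C^{1+\omega}$ for every concave $\omega$ with $\omega(t)/t\to\infty$ as $t\to0$, and in particular for $\beta=1$. His examples are limits of periodic diffeomorphisms whose rotation numbers converge very fast, so the rotation number is produced by the construction and is not prescribed. Some restriction is necessary in that generality (see Proposition \ref{lower}). For a prescribed rotation number such as the golden mean, we know of no earlier example beyond the integral condition. Theorem \ref{main} goes beyond it for every rotation number. We do not know whether the exponent $2/3$ is optimal.

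Two debts should be recorded. Our diffeomorphism is a limit of smooth conjugates of a rotation, as in the method of D. V. Anosov and A. B. Katok \cite{AK70}. The principle that a non-Lipschitz modulus allows one to hide a large distortion in many short intervals is, as we understand it, also behind \cite{Pra26}.

The proof needs only standard facts about continued fractions and circle homeomorphisms, and it is arranged as follows. In section 2 we define the \emph{profiles}, a path of diffeomorphisms of an interval which starts by magnifying its centre and then undoes the magnification. In section 3 we distribute the profiles over a \emph{tower} of the rotation, in such a way that the dynamics changes only in the unswept part of the circle. In section 4 we iterate this step, check that half of the circle is never discarded, and pass to the limit.

\section{Construction of the fundamental pieces: Profiles}

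\subsection{Parameters and denominators}
Fix $\alpha$ and $\beta$ as in Theorem \ref{main}, and let $R$ be the rotation by $\alpha$. Choose $0<\varepsilon<1/10$ with $\frac23(1+2\varepsilon)\leq\beta$, and put
$$m_j=j^{1/2},\quad b_j=j^{\varepsilon},\quad \theta_j=j^{-1-\varepsilon},\quad L_j=j^{1+2\varepsilon},\quad \ell_j=e^{-j^{3/2}/50}.$$
We omit the index $j$ when it is fixed. The letter $C$ stands for constants that depend only on $\varepsilon$ and on three auxiliary functions $\xi,\chi,\psi$ fixed below. We only consider $j\geq j_0$, where $j_0$ is large enough for finitely many elementary inequalities to hold, such as
$$b_{j+1}\leq b+1,\quad 20b\leq m,\quad CLe^{-b}\leq1,\quad Ce^{-b}\leq\theta,\quad CL^2\ell\leq 1.$$

By a \emph{denominator} we mean a denominator $q\geq 2$ of a continued fraction convergent of $\alpha$, and $q^+$ is the next one. Write $\|x\|$ for the distance from $x$ to $\mathbb Z$. We use the following facts, for which we refer to \cite[Chapters V and VI]{Her79}. The last one is the Denjoy--Koksma inequality for an indicator function.
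\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} If $0<|i|<q$, then $\|i\alpha\|>1/(2q)$ and $\|i\alpha\|>\|q\alpha\|$.
\item\label{D2} $\|q\alpha\|<1/q^+$.
\item\label{D3} If $i$ runs over $q$ consecutive integers, the number of points $i\alpha$ in an arc $U$ differs from $q|U|$ by at most $2$.
\end{enumerate}

The next lemma selects the scales of the construction. Its second alternative deals with large partial quotients.

\begin{lemma}\label{scales}
There is an increasing sequence $(Q_j)_{j\geq j_0}$ of denominators, with $Q_{j_0}$ as large as we wish, such that every $j$ is of one of the following types:
\begin{enumerate}[label=(\Alph*)]
\item $e^{5b}\leq Q_{j+1}/Q_j\leq e^{7m}$;
\item $Q_j^+>e^{5m}Q_j$ and $Q_j^+\leq Q_{j+1}\leq e^{6b}Q_j^+$.
\end{enumerate}
Moreover, call $j$ \emph{long} if $Q_{j+1}\geq e^{m_j}Q_j$. Then at least one of any two consecutive indices is long.
\end{lemma}
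\begin{proof}
Let $S_j$ be the set of denominators $q$ with $q^+>e^{5m_j}q$. Call a denominator $q$ \emph{$j$-admissible} if $q\in S_j$ or $S_j\cap[q,e^{5b_j}q]=\emptyset$. For every denominator $q$, the interval $[q,e^{5b_j}q]$ contains a $j$-admissible one. Start with a large $j_0$-admissible $Q_{j_0}$. Given a $j$-admissible $Q=Q_j$, define $\tilde q$ as follows.
\begin{enumerate}
\item If $Q\in S_j$, put $\tilde q=Q^+$.
\item If $Q\notin S_j$ and $S_j$ meets $(Q,e^mQ)$, let $\tilde q$ be a point of the intersection. By admissibility, $\tilde q>e^{5b}Q$.
\item Otherwise, let $\tilde q$ be the least denominator with $\tilde q\geq e^mQ$. Its predecessor lies in $[Q,e^mQ)$ and is not in $S_j$, so $\tilde q\leq e^{6m}Q$.
\end{enumerate}
Let $Q_{j+1}$ be a $(j+1)$-admissible denominator in $[\tilde q,e^{5b_{j+1}}\tilde q]\subset[\tilde q,e^{6b}\tilde q]$. Then $j$ is of type (B) in case (1), and of type (A) in the other two cases. In cases (1) and (3) it is long. In case (2) we have $\tilde q^+>e^{5m}\tilde q$. This forces $Q_{j+1}=\tilde q$ and $Q_{j+2}\geq\tilde q^+$, so $j+1$ is long.
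\end{proof}

Put $\kappa=1/50$, and define
$$w_j=\kappa/Q_j,\qquad \sigma_j=e^{b_j}w_j,\qquad Z_j=[-w_j/4,w_j/4]\subset\T .$$
For a fixed $j$ we also write
$$Q=Q_j,\qquad r=w_{j+1}/w_j\leq e^{-5b},\qquad \tau=e^{-3b}/r\geq1,$$
and we define $\rho$ by requiring that $w\rho\in(-1/2,1/2)$ be congruent to $Q\alpha$ modulo $1$.

\subsection{Profiles}
Fix a smooth odd function $\xi\colon\R\to\R$, supported in $[-2/3,2/3]$, with $|\xi'|\leq1$ and $\xi(s)=s$ for $|s|\leq1/4$. Let $(g_t)_{t\in\R}$ be its flow. Then $g_t(s)=e^ts$ whenever $|s|\leq 1/4$ and $|e^ts|\leq1/4$. Moreover,
\begin{equation}\label{flow}
e^{-|t|}\leq Dg_t\leq e^{|t|},\qquad |D^k\log Dg_t|\leq Ce^{k|t|}\quad(k=1,2,3).
\end{equation}
This follows from the identity $\log Dg_t=\int_0^t\xi'\circ g_u\,du$ by induction on $k$. Indeed, the bounds of order less than $k$ give $|D^ig_u|\leq Ce^{i|u|}$ for $1\leq i\leq k$, and hence $|D^k(\xi'\circ g_u)|\leq Ce^{k|u|}$.

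\begin{proposition}\label{profiles}
For every $j$ there is a family $(\gamma_z)_{z\in\R}$ of smooth diffeomorphisms of $\R$, equal to the identity outside $[-3/4,3/4]$, with the following properties:
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The path $z\mapsto\gamma_z$ is continuous and piecewise smooth, and $\partial_z\gamma_z=v_z\circ\gamma_z$ for vector fields $v_z$ with $\|v_z\|_{C^3}\leq C$.
\item\label{P2} $\gamma_0([-r/4,r/4])\supset[-1/4,1/4]$.
\item\label{P3} The path is constant, equal to some $\gamma_+$, for $z\geq7m$, and constant, equal to some $\gamma_-$, for $z\leq-7m$. Also, $\gamma_+(s)=\gamma_-(s+\rho)-\rho$.
\item\label{P4} If $|z|\geq15b$, there is a possibly empty interval $O_z\subset[-1/4,1/4]$ such that $|\gamma_z(O_z)|\leq e^{-b}$, and outside $O_z$ we have $D\gamma_z\leq\tau$ and $|D^k\log D\gamma_z|\leq C\tau^k$ for $k=1,2,3$.
\end{enumerate}
\end{proposition}
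\begin{proof}
Suppose first that $j$ is of type (A). Put $\mu=\log(1/r)\in[5b,7m]$ and $\gamma_z=g_{\max\{\mu-|z|,0\}}$. Properties \ref{P1}--\ref{P3} are clear, with $\gamma_\pm=\mathrm{id}$. If $|z|\geq15b$, then $\gamma_z=g_t$ with $0\leq t\leq\mu-3b=\log\tau$. So \ref{P4} follows from \eqref{flow}, with $O_z=\emptyset$.

Suppose now that $j$ is of type (B). Here $1/r$ may be enormous, and the flow alone would take too long. We obtain most of the magnification from an additional map $P$, which will never have to be undone. By \ref{D2},
\begin{equation}\label{rho}
0<|\rho|\leq 50e^{-5m},\qquad r\geq\kappa e^{-6b}|\rho|.
\end{equation}
Fix smooth even functions $\chi,\psi\colon\R\to[0,1]$ as follows. The function $\chi$ is supported in $[-1/2,1/2]$ and equals $1$ on $[-1/4,1/4]$. The function $\psi$ is supported in $\{1/2<|y|<1\}$ and equals $1$ on some interval. Put $\delta=e^{-m}/4$, and for $0\leq\nu<1$ let
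$$V(y)=1+\frac{\delta}{|\rho|}\,\chi(y/\delta)-\nu\,\psi(y/\delta)>0.$$
The integral $\int_{-\delta}^\delta 1/V$ is less than $2\delta$ for $\nu=0$, and tends to infinity as $\nu\to1$. Choose $\nu$ so that it equals $2\delta$, and let $P$ be the inverse of $y\mapsto\int_0^y1/V$. Then $P$ is an odd diffeomorphism, it is the identity outside $[-\delta,\delta]$, and $DP=V\circ P$. Since $V\geq\delta/|\rho|$ on $[-\delta/4,\delta/4]$, we get from \eqref{rho} that
\begin{equation}\label{Pbig}
P(r/4)\geq\min\Big\{\frac\delta4,\frac{r\delta}{4|\rho|}\Big\}\geq e^{-7b}\delta.
\end{equation}

Put $\mu=m+7b$ and $\gamma_z(s)=u+(g_t\circ P)(s-u)$, where
$$(t,u)=\begin{cases}
(\max\{\mu-|z|,0\},\,0),&\text{if }z\leq7b,\\
(m,\,-\rho(z-7b)),&\text{if }7b\leq z\leq7b+1,\\
(\max\{\mu+1-z,0\},\,-\rho),&\text{if }z\geq7b+1.
\end{cases}$$
These maps are the identity outside $[-3/4,3/4]$, because $|u|\leq|\rho|\leq1/12$. Property \ref{P3} holds with $\gamma_-=P$. Property \ref{P2} follows from \eqref{Pbig}, since $g_\mu(e^{-7b}\delta)=1/4$.

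If $|z|\geq15b$, then $0\leq t\leq m-3b\leq\log\tau$. Put $O_z=[u-\delta,u+\delta]$. Then $|\gamma_z(O_z)|=2e^t\delta\leq e^{-b}$, and outside $O_z$ the map $\gamma_z$ coincides with $s\mapsto u+g_t(s-u)$. This gives \ref{P4}.

It remains to check \ref{P1}. Outside $[7b,7b+1]$, the field $v_z$ is either zero or a translate of $\pm\xi$. On $[7b,7b+1]$ it is a translate of $\rho(W-1)$, where
$$W=D(g_m\circ P)\circ(g_m\circ P)^{-1}=(Dg_m\cdot V)\circ g_{-m}.$$
For $|y|\leq1/4$ we have
$$|\rho|W(y)=\tfrac14\chi(4y)+|\rho|e^m\big(1-\nu\psi(4y)\big).$$
For $|y|\geq1/4$ we have $W=1/Dg_{-m}$, whose $C^3$ norm is at most $Ce^{4m}$ by \eqref{flow}. In both regions \eqref{rho} shows that the $C^3$ norm of $\rho(W-1)$ is at most $C$.
\end{proof}

\subsection{Changing the profile on a short arc}
Let $F=[a-w,a+w]$ be an arc, and let $\gamma$ be a diffeomorphism of $\R$ which is the identity outside $[-3/4,3/4]$. By \emph{$\gamma$ placed on $F$} we mean the map $a+ws\mapsto a+w\gamma(s)$, $|s|\leq1$. The next lemma estimates the cost of passing from one profile to a nearby one, as seen through a map of bounded distortion.

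\begin{lemma}\label{cost}
Let $H$ be a smooth diffeomorphism from $F$ onto an arc $I$ of length $\lambda$, with $|D^k\log DH|\leq w^{-k}$ for $k=1,2,3$. Let $z\in\R$ and $0\leq\Delta\leq1$, and let $K$ be $\gamma_{z+\Delta}\circ\gamma_z^{-1}$ placed on $F$. Then $\Phi=H\circ K\circ H^{-1}$ is a diffeomorphism of $I$, equal to the identity near the endpoints. Moreover, $DK\leq C$ and
$$|D^k\log D\Phi|\leq C\Delta\lambda^{-k}\qquad(k=0,1,2).$$
\end{lemma}
\begin{proof}
Rescale $F$ and $I$ affinely to $[-1,1]$. Then $e^{-2}\leq DH\leq e^2$, and the derivatives of $H$ up to order four are bounded by $C$. Hence the fields $(DH\cdot v_z)\circ H^{-1}$ have $C^3$ norm at most $C$. The map $\Phi$ is obtained by following these fields from time $z$ to time $z+\Delta$. Gronwall's inequality, applied to the variational equations, gives $\|\Phi-\mathrm{id}\|_{C^3}\leq C\Delta$ and $D\Phi\geq1/C$, and likewise $DK\leq C$. So $\|\log D\Phi\|_{C^2}\leq C\Delta$, and undoing the rescaling finishes the proof.
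\end{proof}

\section{Construction of the building blocks: Towers and their sweepings}

The following definition describes the situation after finitely many steps.

\begin{definition}
A \emph{stage of order $j$} consists of a smooth diffeomorphism $H_j$ of $\T$ and a finite family $\U_j$ of closed arcs with disjoint interiors, called \emph{cells}. We write
$$f_j=H_j\circ R\circ H_j^{-1},\qquad N_j=D\log Df_j,\qquad B_j=\bigcup_{U\in\U_j}H_j(U),$$
and we require the following of every cell $U$:
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $\sigma_j/2\leq|U|\leq\sigma_j$.
\item\label{S2} On $U$ we have $|D(N_j\circ H_j)|\leq\sigma_j^{-1}$ and $|D^k\log DH_j|\leq\sigma_j^{-k}$ for $k=1,2,3$.
\end{enumerate}
A cell $U$ is \emph{tame} if $|H_j(U)|\leq\ell_j$ and $|N_j|\leq L_j$ on $H_j(U)$. The stage is \emph{good} if all its cells are tame and $|B_j|\geq1/2$.
\end{definition}

By \ref{S1} and \ref{S2}, the oscillation of $N_j$ on $H_j(U)$ is at most $1$, and
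\begin{equation}\label{dist}
e^{-1}\frac{|H_j(U)|}{|U|}\leq DH_j\leq e\,\frac{|H_j(U)|}{|U|}\qquad\text{on }U.
\end{equation}
The set $B_j$ is the unswept part of the circle. The definition asks nothing of $H_j$ outside the cells.

Informally, the inductive step works as follows. To keep an interval wandering for a longer time, we must magnify $Z_{j+1}$ onto $Z_j$. If we apply the same magnification on two consecutive iterates of an arc, the dynamics does not change there. We therefore undo the magnification gradually along the orbit, and only while the orbit is in $B_j$. The arcs that still carry almost the whole magnification become useless for later steps, and they form the sweeping. We begin undoing fast enough for the sweeping to remove measure at most $3\theta_j$ from $B_j$.

\begin{proposition}\label{step}
Let $(H_j,\U_j)$ be a good stage of order $j$. There is a stage $(H_{j+1},\U'_{j+1})$ of order $j+1$, with $H_{j+1}=H_j\circ G$, such that:
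\begin{enumerate}[label=(\alph*)]
\item\label{a} $G$ moves every point by at most $2w_j$, and $G(Z_{j+1})\supset Z_j$.
\item\label{b} $f_{j+1}=f_j\circ\Phi$, where $\Phi$ is supported in the interiors of finitely many disjoint arcs of length at most $\ell_j$. On these arcs $|N_{j+1}|\leq CL_j$.
\item\label{c} $\int_{B_j}N_{j+1}^2\leq\int_{B_j}N_j^2+Cj^{1+3\varepsilon}$.
\item\label{d} Each arc $H_{j+1}(U')$ with $U'\in\U'_{j+1}$ lies in some $H_j(U)$ with $U\in\U_j$. These arcs cover $B_j$ except for a set of measure at most $C\theta_j$.
\item\label{e} Suppose that $j$ is long, and let $I=H_j(U)$ with $U\in\U_j$. The arcs $H_{j+1}(U')\subset I$ that are longer than $e^{-m_j/2}|I|$ have total length at most $|I|/4$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $H=H_j$. The proof has three parts.

\vspace{2mm}
\textbf{1.- Defining the tower and the map $G$}
\vspace{2mm}

For $i\in\mathbb Z$, the $i$-th \emph{floor} is the arc $F_i=[i\alpha-w,i\alpha+w]$. By \ref{D1}, any $Q$ consecutive floors are pairwise at distance at least $23w$. Call $F_i$ \emph{usable} if it is contained in a cell. Put $\lambda_i=|H(F_i)|$ if $F_i$ is usable, and $\lambda_i=0$ otherwise. Thus $\lambda_i\leq\ell$ for all $i$.

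Consider any $Q$ consecutive floors and a cell $U$. Since $Q|U|\geq\kappa e^b/2$ is large, \ref{D3} shows that the number of these floors contained in $U$ is between $Q|U|/2$ and $2Q|U|$. By \eqref{dist}, the sum over these floors satisfies
\begin{equation}\label{mass}
\frac{\kappa}{e}\,|H(U)|\leq\sum_{F_i\subset U}\lambda_i\leq4e\kappa\,|H(U)|\leq\frac14|H(U)|.
\end{equation}
Put $c=10^{-3}$. As $|B_j|\geq1/2$, the sum of any $Q$ consecutive $\lambda_i$ is at least $3c$.

Define $(M_i)_{i\in\mathbb Z}$ by $M_0=0$ and $M_{i+1}-M_i=\lambda_i$. Let $i_+$ be the least index with $M_{i_+}\geq c$, and put $i_-=i_+-Q+1$. Then
$$M_{i_-}\leq M_{i_++1}-3c\leq c+2\ell-3c\leq-c.$$
In particular $i_-<0<i_+$. The \emph{tower} consists of the $Q$ floors $F_i$ with $i_-\leq i\leq i_+$, and from now on we consider no other floors. Since they are disjoint, $|M_i|\leq1$ for these indices.

Let $\zeta$ be the odd function given by
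$$\zeta(M)=15b\min\{M/\theta,1\}+7mM/c\qquad(M\geq0).$$
Put $z_i=\zeta(M_i)$, and $\Delta_i=z_{i+1}-z_i$ for $i_-\leq i<i_+$. Then $z_0=0$, $z_{i_+}\geq7m$ and $z_{i_-}\leq-7m$. Using $b/\theta=L$ and the Cauchy--Schwarz inequality, we get
\begin{equation}\label{Delta}
0\leq\Delta_i\leq CL\lambda_i,\qquad
\sum_{\lambda_i>0}\frac{\Delta_i^2}{\lambda_i}\leq\int_{-1}^1(\zeta')^2\leq C\Big(\frac{b^2}{\theta}+m^2\Big)\leq Cj^{1+3\varepsilon}.
\end{equation}
In particular $\Delta_i=0$ unless $F_i$ is usable, and always $\Delta_i\leq CL\ell\leq1/L$.

Let $G$ be $\gamma_{z_i}$ placed on $F_i$ for each floor of the tower, and the identity elsewhere. It is a smooth diffeomorphism that preserves each floor, and \ref{a} follows from \ref{P2}.

\begin{fact}\label{conj}
We have $G\circ R\circ G^{-1}=R\circ K$, where $K$ is $\gamma_{z_{i+1}}\circ\gamma_{z_i}^{-1}$ placed on $F_i$ for $i_-\leq i<i_+$, and the identity elsewhere.
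\end{fact}
\begin{proof}[Proof of Fact \ref{conj}]
The formula is clear on the union $E$ of these floors, since $R(F_i)=F_{i+1}$. Let $G_\pm$ be $\gamma_\pm$ placed on $F_{i_\pm}$ and extended by the identity. Then $G=G_+$ outside $E$ and $G=G_-$ outside $R(E)$. Hence $G\circ R\circ G^{-1}=G_-\circ R\circ G_+^{-1}$ outside $E$.

For type (A), both $G_\pm$ are the identity. For type (B), the centre of $R(F_{i_+})$ is $i_-\alpha+w\rho$, and \ref{P3} says that $G_-=R\circ G_+\circ R^{-1}$. In both cases $G_-\circ R\circ G_+^{-1}=R$.
\end{proof}

\vspace{2mm}
\textbf{2.- Estimating the new diffeomorphism}
\vspace{2mm}

By Fact \ref{conj}, we have $f_{j+1}=f_j\circ\Phi$ with $\Phi=H\circ K\circ H^{-1}$. This map differs from the identity only on the arcs $I=H(F_i)$ with $\Delta_i>0$. Fix such an arc. The floor $F_i$ is usable and $\sigma\geq w$, so Lemma \ref{cost} applies. Writing $N_\Phi=D\log D\Phi$, we have on $I$
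\begin{equation}\label{chain}
N_{j+1}=(N_j\circ\Phi)\,D\Phi+N_\Phi,
\end{equation}
together with
$$|D\Phi-1|\leq C\Delta_i\leq 1/L,\qquad |N_\Phi|\leq C\Delta_i/\lambda_i\leq CL,\qquad\int_IN_\Phi=0.$$
The integral vanishes because $D\Phi=1$ at both endpoints of $I$. Since $|N_j|\leq L$ on $I$, this proves \ref{b}.

Let $y$ be one of the values of $N_j$ on $I$. Then $N_j=y+h_0$ and $(N_j\circ\Phi)D\Phi=y+h_1$ on $I$, where $|h_0|\leq1$ and $|h_1|\leq2$. The cross term $2y\int_IN_\Phi$ is zero, so
$$\int_I(N_{j+1}^2-N_j^2)=\int_I\big(2y(h_1-h_0)+(h_1+N_\Phi)^2-h_0^2\big)\leq CL\lambda_i+C\frac{\Delta_i^2}{\lambda_i}.$$
All these arcs lie in $B_j$. Summing over $i$ and using \eqref{Delta}, we obtain \ref{c}.

We shall also need the estimate
\begin{equation}\label{DN}
|D(N_{j+1}\circ H)|\leq CL/w\qquad\text{on every cell of }\U_j.
\end{equation}
Outside the floors with $\Delta_i>0$ it follows from \ref{S2}. On such a floor, \eqref{chain} reads
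$$N_{j+1}\circ H=(N_j\circ H\circ K)\cdot(D\Phi\circ H)+N_\Phi\circ H,$$
and $DH\leq C\lambda_i/w$ there. By \ref{S2} and Lemma \ref{cost}, the three terms of the derivative are bounded by $C/\sigma$, $CL\Delta_i/w$ and $C\Delta_i/(\lambda_iw)$ respectively. Each of them is at most $CL/w$.

\vspace{2mm}
\textbf{3.- Removing the sweeping and defining the new cells}
\vspace{2mm}

Every cell $U\in\U_j$ splits into the floors contained in it, the \emph{corridors} between consecutive such floors, and two \emph{end arcs}. The map $G$ preserves each of these floors and is the identity on each corridor. We discard three kinds of pieces.

First, we discard the end arcs. By \ref{D3} each has length at most $3/Q=150w$. By \eqref{dist}, their images under $H$ have total length at most $Ce^{-b}$.

Second, we discard the usable floors with $|M_i|<\theta$. These form the \emph{sweeping}. The sum of the corresponding $\lambda_i$ is at most $2\theta+\ell\leq3\theta$.

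Third, each remaining usable floor has $|z_i|\geq15b$, and we discard from it the arc $i\alpha+wO_{z_i}$ given by \ref{P4}. The image of this arc under $H\circ G$ has length at most $Ce^{-b}\lambda_i$.

We are left with the corridors, and with one or two arcs in each remaining usable floor. All of them have length at least $w/2$, while $\sigma_{j+1}=e^{b_{j+1}}rw\leq w/2$. Divide each of them into closed arcs with lengths between $\sigma_{j+1}/2$ and $\sigma_{j+1}$, and let $\U'_{j+1}$ be the resulting family. Then \ref{S1} and \ref{d} hold.

Let us verify \ref{S2} on a new cell $U'\subset U$. We have $G(U')\subset U$. By \ref{P4} and $\tau\geq1$, we have on $U'$
$$DG\leq\tau,\qquad|D^k\log DG|\leq C(\tau/w)^k\quad(k=1,2,3),$$
and hence $|D^kG|\leq C\tau(\tau/w)^{k-1}$ for the same $k$. Apply the chain rule to
$$\log DH_{j+1}=(\log DH)\circ G+\log DG\quad\text{and}\quad N_{j+1}\circ H_{j+1}=(N_{j+1}\circ H)\circ G.$$
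Using \ref{S2} on $U$ and \eqref{DN}, we find
$$|D^k\log DH_{j+1}|\leq C(\tau/w)^k,\qquad|D(N_{j+1}\circ H_{j+1})|\leq CL\tau/w.$$
Now $\tau/w=e^{-3b}/w_{j+1}\leq e^{-b}/\sigma_{j+1}$ and $CLe^{-b}\leq1$. So \ref{S2} holds at order $j+1$, and no constant is carried over to the next stage.

Finally, suppose that $j$ is long, so that $r\leq e^{-m}$. If $U'$ lies in a corridor of $U$, then \eqref{dist} gives
$$|H_{j+1}(U')|\leq 2e\,\frac{\sigma_{j+1}}{\sigma_j}\,|H(U)|\leq2e^2r\,|H(U)|\leq e^{-m/2}|H(U)|.$$
The other new cells in $U$ lie in floors, so \ref{e} follows from \eqref{mass}.
\end{proof}

\section{Construction of the diffeomorphism}

Take $Q_{j_0}$ in Lemma \ref{scales} so large that $\sigma_{j_0}\leq\ell_{2j_0}$. Let $H_{j_0}$ be the identity, and let $\U_{j_0}$ be a partition of $\T$ into arcs satisfying \ref{S1}. This is a good stage, with $N_{j_0}=0$ and $B_{j_0}=\T$. Given a good stage of order $j$, apply Proposition \ref{step}, and let $\U_{j+1}$ consist of the tame cells of $\U'_{j+1}$. We must first show that this process never stops.

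\subsection{The measure of the unswept set}

\begin{proposition}\label{good}
If $j_0$ is large enough, then $|B_j|\geq1/2$ for all $j\geq j_0$. Hence all the stages are good.
\end{proposition}
\begin{proof}
Suppose that the stages of orders $j_0,\dots,j_1$ are good. We estimate the measure of $\T\setminus B_{j_1+1}$. By Proposition \ref{step}\ref{d}, the applications of that proposition discard a set of measure at most $C\sum_{j\geq j_0}\theta_j$. It remains to count the cells that fail to be tame, which may happen for two reasons.

\vspace{2mm}
\textbf{1.- Cells on which $N_j$ is too large}
\vspace{2mm}

Let $E_{j+1}$ be the union of the arcs $H_{j+1}(U')$, $U'\in\U'_{j+1}$, on which $|N_{j+1}|$ exceeds $L_{j+1}$ somewhere. Since the oscillation of $N_{j+1}$ on each of them is at most $1$, we have $N_{j+1}^2\geq L_{j+1}^2/2$ on $E_{j+1}$. The sets $E_{j+1}$ and $B_{j+1}$ lie in $B_j$, and their intersection is finite. Put $A_j=L_j^{-2}\int_{B_j}N_j^2$. Dividing the inequality of Proposition \ref{step}\ref{c} by $L_{j+1}^2\geq L_j^2=j^{2+4\varepsilon}$, we get
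$$A_{j+1}+\tfrac12|E_{j+1}|\leq A_j+Cj^{-1-\varepsilon}.$$
As $A_{j_0}=0$, it follows that $\sum_{j=j_0}^{j_1}|E_{j+1}|\leq C\sum_{j\geq j_0}\theta_j$.

\vspace{2mm}
\textbf{2.- Cells whose image is too long}
\vspace{2mm}

Fix $n$ with $j_0<n\leq j_1+1$. We estimate the total length of the arcs $H_n(U')$, $U'\in\U'_n$, that are longer than $\ell_n$. If $n\leq2j_0$ there are none, because each arc lies in a cell of $\U_{j_0}$. Suppose that $n>2j_0$. Put $a=4/\sqrt n$, and for $n/2\leq j\leq n$ let
$$X_j=\sum_{U'\in\U'_j}|H_j(U')|^{1+a}\leq1.$$
By Proposition \ref{step}\ref{d}, this sequence is non-increasing. If $j\in[n/2,n)$ is long, then $am_j/2\geq\sqrt2$, and Proposition \ref{step}\ref{e} gives
$$X_{j+1}\leq\big(\tfrac14+e^{-\sqrt2}\big)X_j\leq\tfrac12X_j.$$
By Lemma \ref{scales}, there are at least $n/4-1$ long indices in $[n/2,n)$. So $X_n\leq2^{1-n/4}$, and the total length in question is at most
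$$X_n\,\ell_n^{-a}\leq2^{1-n/4}e^{4n/50}\leq2e^{-n/20}.$$

Adding the three contributions, we obtain
$$|\T\setminus B_{j_1+1}|\leq C\sum_{j\geq j_0}\theta_j+2\sum_{n>2j_0}e^{-n/20}.$$
The right hand side does not depend on $j_1$, and it is less than $1/2$ when $j_0$ is large.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\varphi_j=\log Df_j$. By Proposition \ref{step}\ref{b} and induction, $|D\varphi_j|=|N_j|\leq CL_j$ on the whole circle. The difference $\varphi_{j+1}-\varphi_j$ is supported in the interiors of disjoint arcs of length at most $\ell_j$, so $\|\varphi_{j+1}-\varphi_j\|_\infty\leq CL_j\ell_j$. Since $L_{j+1}\ell_{j+1}\leq L_j\ell_j/2$, the functions $\varphi_j$ converge uniformly to a function $\varphi$, and
\begin{equation}\label{tail}
\|\varphi-\varphi_j\|_\infty\leq CL_j\ell_j.
\end{equation}
In particular the maps $f_j$ are uniformly Lipschitz, and Proposition \ref{step}\ref{b} gives $d(f_{j+1}(x),f_j(x))\leq C\ell_j$ for all $x$. Therefore $(f_j)$ converges in the $C^1$ topology to a diffeomorphism $f$ with $Df=e^\varphi$.

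\begin{fact}\label{reg}
The diffeomorphism $f$ is of class $C^{1+\omega}$.
\end{fact}
\begin{proof}[Proof of Fact \ref{reg}]
Let $t=d(x,y)\in(0,1/2]$, and let $j\geq j_0$ be the least index with $\ell_j\leq t$. By \eqref{tail},
$$|\varphi(x)-\varphi(y)|\leq CL_jt+CL_j\ell_j\leq Cj^{1+2\varepsilon}t.$$
By the choice of $j$, we have $j\leq j_0+1+(50\log1/t)^{2/3}$. Since $\frac23(1+2\varepsilon)\leq\beta$, the last expression is at most a constant multiple of $\omega(t)$. The same then holds for $Df=e^\varphi$.
\end{proof}

Next put $\pi_j=H_j^{-1}$. By Proposition \ref{step}\ref{a}, the uniform distance between $\pi_{j+1}$ and $\pi_j$ is at most $2w_j$. Also $w_{j+1}\leq w_j/2$. So $(\pi_j)$ converges uniformly to a continuous monotone map $\pi$ of degree one, at distance at most $4w_j$ from $\pi_j$. Passing to the limit in $\pi_j\circ f_j=R\circ\pi_j$ gives $\pi\circ f=R\circ\pi$. Hence $f$ has rotation number $\alpha$.

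Let $J=Z_{j_0}$. By Proposition \ref{step}\ref{a}, the arcs $H_j(Z_j)$ increase with $j$, so $\pi_j(J)\subset Z_j$ for all $j$. Thus $\pi(J)=\{0\}$ and $f^n(J)\subset\pi^{-1}(n\alpha)$ for every $n\in\mathbb Z$. These sets are pairwise disjoint, so $J$ is a wandering interval.

Finally, the minimal set of $f$ consists of the points near which $\pi$ is not constant (see \cite[Chapter I]{MS93}). Let $x\in\bigcap_jB_j$. For every $j$, the point $x$ lies in an arc $H_j(U)$, $U\in\U_j$, of length at most $\ell_j$. The image of this arc under $\pi$ has length at least $\sigma_j/2-8w_j>0$. So $x$ belongs to the minimal set. The sets $B_j$ decrease, and their intersection has measure at least $1/2$ by Proposition \ref{good}. This completes the proof.
\end{proof}

\subsection{A restriction on the modulus}
We close by showing that in Theorem \ref{main} one cannot replace $\omega$ by an arbitrary modulus weaker than Lipschitz. The argument is Denjoy's.

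\begin{proposition}\label{lower}
Let $\alpha$ have bounded partial quotients, and let $\omega$ be a concave modulus of continuity with $\omega(t)=o(t\log\log1/t)$ as $t\to0$. Then no Denjoy counterexample of class $C^{1+\omega}$ has rotation number $\alpha$.
\end{proposition}
\begin{proof}
Suppose that $f$ is such a map, with wandering interval $J$. Let $\pi$ be a monotone semiconjugacy from $f$ to $R$ with $\pi(J)=\{0\}$. In this proof the constants may depend on $f$.

For a denominator $q$, let $I$ be the preimage under $\pi$ of the short closed arc between $-q\alpha$ and $0$. It contains $J$ and $f^{-q}(J)$, and by \ref{D1} the arcs $f^i(I)$, $0\leq i<q$, are pairwise disjoint. By concavity, the oscillation of $\log Df^q$ on $I$ is at most
$$C\sum_{i=0}^{q-1}\omega(|f^i(I)|)\leq Cq\,\omega(1/q).$$
The mean value theorem now gives
$$|f^q(J)|\,|f^{-q}(J)|\geq|J|^2e^{-Cq\,\omega(1/q)}.$$
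The $n$-th denominator $q_n$ grows at most exponentially in $n$, so $q_n\omega(1/q_n)=o(\log n)$. Hence $|f^{q_n}(J)|+|f^{-q_n}(J)|\geq|J|/n$ for all large $n$. This is impossible, since the iterates of $J$ are pairwise disjoint.
\end{proof}

\end{document}
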